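# Uniform bounds and vanishing for the monodromy of Milnor fibers of arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an essential arrangement of $d$ complex lines, we bound the multiplicity of every nontrivial monodromy eigenvalue on $H^1$ of the Milnor fiber $F$ by an absolute constant, and deduce $b_1(F)\le d+15$. For real line arrangements we prove the sharp bound $b_1(F)\le d+1$ and show that $-1$ is never an eigenvalue. For hyperplane arrangements of rank at least five we prove that the monodromy on $H^1(F,\mathbb C)$ is trivial. This fails in rank four.

## 1. Introduction

Let $\mathcal A$ be a central arrangement of $d$ distinct complex hyperplanes, of rank at least $3$, with defining polynomial $Q$ and Milnor fiber $F=\{Q=1\}$. Rank $3$ is the case of an essential line arrangement in $\mathbb P^2$. The monodromy on $H^1(F,\mathbb C)$ is semisimple, with characteristic polynomial
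$$(t-1)^{d-1}\prod_{k\ge2}\Phi_k(t)^{e_k}.$$
Here $\Phi_k$ is the $k$-th cyclotomic polynomial, $e_k=\dim H^1(F)_\lambda$ for any $\lambda$ of order $k$, and $e_k=0$ unless $k\mid d$.

We call the rank two flats $p$ *points*, and write $m_p$ for the number of hyperplanes through $p$. Put
$$\Sigma_k=\{p:\ m_p\ge3,\ k\mid m_p\}.$$

### Previous results

The following results concern essential line arrangements.

- Extending a theorem of Libgober, Bailet and Yoshinaga [BY] proved that $e_{\ell^s}=0$, for $\ell$ prime, if some line contains at most one point of multiplicity divisible by $\ell$. After work of Bailet, Dimca and Yoshinaga [BDY], Xie [X] proved for every $k$ that $e_k=0$ if some line contains just one point of $\Sigma_k$.
- The strongest general result is due to Xie, Yu and Zheng [XYZ]. They proved that $e_k\neq0$ implies $d^2\le\sum_{p\in\Sigma_k}m_p^2$, as well as a weighted version of this inequality. They deduced that $e_k=0$ for $k\ge6$, and that $e_5=0$ for real arrangements. Their results do not bound the remaining multiplicities.
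- Papadima and Suciu [PS2] proved that $e_3\le2$ if no $m_p$ is a multiple of $3$ greater than $3$.
- For real arrangements containing a so-called sharp pair of lines, $e_k\le1$ by [Y], and $e_k=0$ for $k\ne3$ by [XY, XYZ].

To my knowledge, no bound independent of $d$ was known in general for any of $e_2,e_3,e_4,e_5$.

### New results

None of the following theorems has a hypothesis on the multiplicities $m_p$.

**Theorem A.** For every essential complex line arrangement,
$$e_2\in\{0,2\},\qquad e_3\le4,\qquad e_4\le7,\qquad e_5\le1 .$$
Moreover, at most one of the three numbers $e_2+e_4$, $e_3$, $e_5$ is nonzero. Consequently $b_1(F)\le d+15$.

**Theorem B.** For every essential complexified real line arrangement, $e_2=0$ and $e_3+e_4\le1$. Consequently $b_1(F)\in\{d-1,\,d+1\}$.

**Theorem C.** If $\mathcal A$ has rank $4$, then $e_k=0$ for $k\neq3$, and $e_3\le2$. If $\mathcal A$ has rank at least $5$, then $e_k=0$ for all $k\ge2$, so $b_1(F)=d-1$.

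The bound on $e_2$ is attained by the Hesse arrangement, and the value $d+1$ in Theorem B by the arrangement $A_3$. The rank five threshold is optimal, because $e_3=1$ for the reflection arrangement $D_4$. I do not claim that the other bounds are sharp. In particular, I do not decide whether order $5$ occurs for complex line arrangements, or order $4$ for real ones.

The proofs combine an inequality that refines the criterion of [XYZ] by taking the multiplicity into account (§2), a Hirzebruch inequality for colored arrangements (§3), and, in the real case, an Euler characteristic count (§7).

### Results used

Besides standard facts on algebraic surfaces [BHPV], we use the following.

**(F1)** A generic linear section of $\mathcal A$ of rank at least $3$ has the same points, multiplicities and numbers $e_k$. This follows from the Zariski–Lefschetz theorem for the fundamental group of the complement.

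**(F2)** We have $e_k=0$ for $k\ge6$, and $e_5=0$ for real line arrangements [XYZ].

**(F3)** If $k$ is a power of a prime $\ell$ and $e_k\neq0$, there is a nonconstant map $c:\mathcal A\to\mathbb F_\ell$ with the following property. At every point $p$, either $c$ is constant on the hyperplanes through $p$, or $\ell\mid m_p$ and $\sum_{L\ni p}c(L)=0$. This is the modular bound [PS1, Theorem 11.3] combined with [PS2, Lemma 3.1].

**(F4)** Suppose that $d$ nonzero vectors in $\mathbb C^r$ are given, and that every subspace of dimension $j$, with $0<j<r$, contains fewer than $jd/r$ of them. Then, for some Hermitian inner product, the orthogonal projections onto these vectors sum to $\frac dr I$. This is the Kempf–Ness theorem [KN] for stable configurations of points in $\mathbb P^{r-1}$; see also [dBP2].

We also use the count of ordered pairs
$$\sum_p m_p(m_p-1)=d^2-d. \tag{1}$$

## 2. A multiplicity inequality

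In this section $\mathcal A$ is an essential line arrangement, $k\ge2$ divides $d$, and $\zeta=e^{2\pi i/k}$.

### The cyclic cover

The following construction is standard; compare [XYZ, §2]. Let $X$ be the blowup of $\mathbb P^2$ at the points with $m_p\ge3$. Write $E_p$ for the exceptional curves, $\tilde L$ for the strict transform of $L\in\mathcal A$, and $H$ for the pullback of the class of a line.

Let $Y\to X$ be the normalization of $X$ in the function field of $w^k=Q(x,y,1)$, and let $S\to Y$ be the minimal resolution. Denote the resulting maps by $\rho:S\to X$ and $\varpi:S\to\mathbb P^2$. The group $G=\langle\sigma\rangle$ of order $k$, with $\sigma^*w=\zeta w$, acts on $Y$ and $S$.

Over a node of the total transform of $\mathcal A$, the surface $Y$ is locally the normalization of $w^k=x^ay$. This is a toric surface on which $G$ acts through the torus. Hence the components of the *boundary* $\varpi^{-1}(\bigcup L)$ are all $G$-stable, and they are of four kinds.

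1. Rational curves contracted by $S\to Y$. They form chains.
2. One rational curve $R_L$ over each $\tilde L$.
3. One curve over each $E_p$ with $p\notin\Sigma_k$. A nontrivial subgroup of $G$ fixes it pointwise.
4. One smooth curve $C_p=\rho^*E_p$ for each $p\in\Sigma_k$. It is the cyclic cover $v^k=Q_p(1,s)$ of $E_p$, where $Q_p(x,y)$ is the product of the equations of the lines through $p$, in affine coordinates centered at $p$.

For $0<j<k$ with $\gcd(j,k)=1$, put
$$V_j=\{\omega\in H^0(S,\Omega^1_S):\ \sigma^*\omega=\zeta^{-j}\omega\}.$$
The complement $S^\circ$ of the boundary is the quotient of $F$ that has degree $k$ over $\mathbb P^2\setminus\bigcup L$. Since the boundary components are $G$-stable, the Gysin sequence shows that $H^1(S)$ and $H^1(S^\circ)$ have the same nontrivial eigenspaces. The Hodge decomposition then gives
$$e_k=\dim V_j+\dim V_{k-j}. \tag{2}$$

A form $\omega\in V_j$ pulls back to zero on the curves of kinds 1–3. On $C_p$ it has the form
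$$\omega|_{C_p}=f(x,y)\,\frac{x\,dy-y\,dx}{Q_p(x,y)^{j/k}},\qquad f \text{ homogeneous of degree } \frac{jm_p}{k}-2. \tag{3}$$
For $p\in\Sigma_k$ define
$$h_p(\omega)=\frac1k\int_{C_p}i\,\omega\wedge\bar\omega .$$
This is a positive semidefinite Hermitian form on $V_j$. By (3), its rank is at most $jm_p/k-1$.

### Two identities

Xie, Yu and Zheng apply the Hodge index theorem to the class of $i\,\omega\wedge\bar\omega$. We use the same class, but compute it and then let $\omega$ vary.

**Lemma 1.** There is a positive definite Hermitian form $h$ on $V_j$ such that, for all $\omega\in V_j$ and all $L\in\mathcal A$,
$$h(\omega)=\sum_{p\in L\cap\Sigma_k}h_p(\omega),\qquad h(\omega)^2=\sum_{p\in\Sigma_k}h_p(\omega)^2. \tag{4}$$

*Proof.* The class $\theta=[i\,\omega\wedge\bar\omega]\in H^2(S,\mathbb R)$ is $G$-invariant and vanishes on the curves contracted by $S\to Y$. So it comes from $H^2(Y,\mathbb R)^G=H^2(X,\mathbb R)$. Write $\theta=\rho^*\vartheta$.

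By the projection formula, $\vartheta\cdot E_p$ equals $h_p(\omega)$ for $p\in\Sigma_k$, and equals $0$ otherwise. Thus
$$\vartheta=h(\omega)H-\sum_{p\in\Sigma_k}h_p(\omega)E_p$$
for some real number $h(\omega)$. The identities (4) are the equations $\vartheta\cdot\tilde L=0$ and $\vartheta^2=0$. These hold because $\omega$ vanishes on the components of $\rho^*\tilde L$, and because $\omega\wedge\omega=0$.

The first identity shows that $h$ is a semidefinite Hermitian form. If $h(\omega)=0$, the second gives $\theta=0$. Pairing with a Kähler class then gives $\omega=0$. ∎

These identities already contain the theorem of [BY], for every $k$. If $L\cap\Sigma_k$ is empty, then $h=0$. If $L\cap\Sigma_k=\{p\}$, then $h=h_p$, so $h_q=0$ for $q\neq p$, and a line not through $p$ gives $h=0$.

Summing the first identity over $L$ gives $d\,h(\omega)=\sum m_ph_p(\omega)$. Cauchy–Schwarz and the second identity then yield the inequality of [XYZ], in the form
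$$d^2\le\sum_{p\in\Sigma_k,\ h_p(\omega)\ne0}m_p^2\qquad\text{for every nonzero }\omega\in V_j. \tag{5}$$

**Proposition 2.** Suppose that $\dim V_j\ge e\ge1$, and put $\nu(m)=\min(e,\,jm/k-1)$. Then
$$d^2\le\frac{e+1}{e}\sum_{p\in\Sigma_k}\frac{\nu(m_p)}{\nu(m_p)+1}\,m_p^2 .$$

*Proof.* Choose a subspace $W\subset V_j$ of dimension $e$, with inner product $h$. On $W$ write $h_p(\omega)=\langle A_p\omega,\omega\rangle$, and put $a_p=\operatorname{tr}A_p$. The first identity in (4) gives $\sum_p m_pa_p=de$.

On the unit sphere of $\mathbb C^e$, the mean of $|z_a|^2|z_b|^2$ is $(1+\delta_{ab})/(e(e+1))$. Averaging the second identity in (4) over the unit sphere of $W$ therefore gives
$$e(e+1)=\sum_p\left(a_p^2+\operatorname{tr}A_p^2\right).$$
Discard the points with $A_p=0$. For the others, $1\le\operatorname{rank}A_p\le\nu(m_p)$, so $\operatorname{tr}A_p^2\ge a_p^2/\nu(m_p)$. By Cauchy–Schwarz,
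$$d^2e^2\le\left(\sum_p\frac{\nu(m_p)+1}{\nu(m_p)}a_p^2\right)\left(\sum_p\frac{\nu(m_p)}{\nu(m_p)+1}m_p^2\right)\le e(e+1)\sum_p\frac{\nu(m_p)}{\nu(m_p)+1}m_p^2 .\qquad∎$$

Equality holds for the Hesse arrangement with $(k,j,e)=(4,3,2)$, and for the dual Hesse arrangement with $(k,j,e)=(3,2,2)$.

## 3. A colored Hirzebruch inequality

In this section $\mathcal A$ has rank $r\ge3$, and **we assume that $e_k\ne0$ for some $k\geq 2$**. We identify a flat with the set of hyperplanes containing it.

**Lemma 3.** Every flat $Z$ of rank $j$, with $0<j<r$, satisfies $|Z|<jd/r$.

*Proof.* By (F1) and (F2), $k$ is a prime power. Color $\mathcal A$ by the map $c$ of (F3). This coloring has the following property:

$(*)$ If all hyperplanes through a point, except possibly one, have color $a$, then they all have color $a$.

Indeed, $\ell\mid m$ and $(m-1)a+b=0$ imply $b=a$. In particular, two hyperplanes of different colors meet in a point of multiplicity at least $3$.

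We claim that $Z$ lies in a flat $Z'$ of rank $j+1$ with $|Z'|>\frac32|Z|$. Choose $Z'\supset Z$ of rank $j+1$ on which $c$ is not constant. For $L\in Z'\setminus Z$ and $K\in Z$, the rank two flat spanned by $L$ and $K$ is contained in $Z'$ and meets $Z$ only in $K$. If $c$ were constant on $Z'\setminus Z$, then $(*)$ would make it constant on $Z'$. So $Z'\setminus Z$ has at least two colors, and we can choose $L\in Z'\setminus Z$ whose color occurs on at most half of $Z$.

For each $K\in Z$ with $c(K)\neq c(L)$, the flat spanned by $L$ and $K$ has a third member. These members lie in $Z'\setminus(Z\cup\{L\})$ and are distinct for distinct $K$. This proves the claim.

For $j\ge2$, iteration gives
$$\frac{|Z|}{d}<\left(\frac23\right)^{r-j}\le\prod_{i=j}^{r-1}\frac{i}{i+1}=\frac jr .$$
The case $j=2$ gives $d>r$, which is the case $j=1$. ∎

De Borbon and Panov [dBP2] derive Hirzebruch-type inequalities from the metric in (F4) and the frame potential. We follow their method. The new ingredient is to apply positivity of the frame potential to each color class separately.

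**Proposition 4.** Color $\mathcal A$ in any way. Let $x_i=x_i(p)$ be the number of hyperplanes of color $i$ through $p$. There are vectors $N_i=N_i(p)\in\mathbb R^3$ with $|N_i|\le x_i$ such that the numbers
$$\Lambda_p=(r-2)\Big(2m_p^2-\sum_ix_i^2\Big)+r\Big(2\Big|\sum_iN_i\Big|^2-\sum_i|N_i|^2\Big)-2rm_p$$
satisfy
$$\sum_p\left(\Lambda_p+2m_p^2\right)\le2d^2-2rd. \tag{6}$$

*Proof.* The defining linear forms span a space of dimension $r$. By Lemma 3 and (F4), it has an inner product for which the orthogonal projections $\Pi_L$ onto these forms sum to $\frac drI$. Put
$$\psi(L,K)=2r\operatorname{tr}\big[(\Pi_L-\tfrac1rI)(\Pi_K-\tfrac1rI)\big]=2r\operatorname{tr}(\Pi_L\Pi_K)-2 .$$
For any $B\subset\mathcal A$, the sum of $\psi$ over $B\times B$ is $2r$ times a squared norm. It is therefore nonnegative, and it is zero for $B=\mathcal A$.

Let $q(L,K)=1$ if $L$ and $K$ have the same color, and $q(L,K)=2$ otherwise. Applying the preceding remark to $\mathcal A$ and to the color classes gives
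$$\sum_{L,K\in\mathcal A}q(L,K)\,\psi(L,K)\le0. \tag{7}$$

The forms of the hyperplanes through a point $p$ span a Hermitian plane. Identify its projectivization with the unit sphere in $\mathbb R^3$ in the usual way. Each $L\ni p$ then gives a unit vector $n_L$, and $\operatorname{tr}(\Pi_L\Pi_K)=\frac12(1+n_L\cdot n_K)$. Hence
$$\psi(L,K)=r-2+r\,n_L\cdot n_K .$$
Let $N_i$ be the sum of the vectors $n_L$ of color $i$. The sum of $q\psi$ over all ordered pairs through $p$, including the diagonal, is $\Lambda_p+2rm_p$. Each diagonal term is $2r-2$, so the off-diagonal terms sum to $\Lambda_p+2m_p$.

Each pair of distinct hyperplanes passes through exactly one point. So (7) says
$$\sum_p(\Lambda_p+2m_p)\le-(2r-2)d .$$
Adding twice (1) gives (6). ∎

The definition of $\Lambda_p$ gives two estimates:
$$\Lambda_p\ge2(r-2)m_p^2-2rm_p-2(r-1)\sum_ix_i^2\qquad\text{for all }p, \tag{8}$$
$$\Lambda_p+2m_p^2\ge r\,m_p(m_p-2)\ge0\qquad\text{if $p$ is monochromatic.} \tag{9}$$
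With a single color, (1), (6) and (9) give
$$\sum_pm_p(m_p-4)<0\ \text{ if }r=3,\qquad\quad\sum_pm_p(m_p-3)<0\ \text{ if }r=4. \tag{10}$$
These uncolored inequalities are known; see [dBP1, dBP2].

## 4. Orders two, three and four, and rank four

Suppose that $\dim V_j\ge e\ge1$, for $\mathcal A$ or for its generic plane section. Call an integer $m$ *resonant* if $m\ge3$ and $k\mid m$. Define
$$u(m)=\begin{cases}1-m+\dfrac{e+1}{e}\cdot\dfrac{\nu(m)}{\nu(m)+1}\,m&\text{if $m$ is resonant},\\[2mm] 1-m&\text{otherwise.}\end{cases}$$
Since $\nu(m)\le e$, we always have $u(m)\le1$. Proposition 2 and (1) give
$$\sum_pm_p\,u(m_p)\ge d>0. \tag{11}$$

### The bounds on $e_2,e_3,e_4$ in Theorem A

By (10) and (11), there is no $\gamma\ge0$ such that $u(m)\le\gamma(m-4)$ for all $m\ge2$.

With $\gamma=\frac12$, this inequality holds for all nonresonant $m$ and for all $m\ge6$. In each of the following cases it also holds for the one remaining value of $m$.

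| $(k,j,e)$ | remaining value |
|---|---|
| $(2,1,2)$ | $u(4)=0$ |
| $(3,1,1)$ | $u(3)=-2$ |
| $(4,1,1)$ | $u(4)=-3$ |
| $(4,3,8)$ | $u(4)=0$ |

So these four cases are impossible.

For $(k,j,e)=(3,2,5)$ take $\gamma=\frac15$. The inequality again holds for nonresonant $m$. For resonant $m$ we have $\nu(m)+1\le 2m/3$, so
$$u(m)\le1-m+\tfrac65\left(m-\tfrac32\right)=\tfrac15(m-4).$$
This case is impossible too. We have shown:

- for $k=2$, $\dim V_1\le1$;
- for $k=3$, $V_1=0$ and $\dim V_2\le4$;
- for $k=4$, $V_1=0$ and $\dim V_3\le7$.

By (2), $e_2\in\{0,2\}$, $e_3\le4$ and $e_4\le7$.

### Coprime orders exclude each other

Suppose that $e_k\neq0$ and $e_{k'}\ne0$, with $k,k'$ coprime. Let $u,u'$ be corresponding functions with $e=1$. If $m$ is resonant for neither order, then $u(m)+u'(m)=2-2m$. If it is resonant for exactly one, then $m\ge3$ and the sum is at most $2-m$. If it is resonant for both, then $m\ge6$ and the sum is at most $2$.

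In every case $u(m)+u'(m)\le m-4$. This contradicts (10) and (11).

### Theorem C in rank four

By (10) and (11), the inequality $u(m)\le m-3$ cannot hold for all $m\ge2$. It does hold for nonresonant $m$ and for $m\ge4$. So it fails for $m=3$, which must be resonant. Hence $k=3$.

For $(k,j,e)=(3,2,3)$ we have $u(3)=0$, so this case is impossible. Since $V_1=0$, we get $e_3\le2$.

## 5. Order five

Let $\mathcal A$ be an essential line arrangement and let $k=5$. Put $W=V_2\oplus V_3$. By (2), $\dim W=e_5$.

**Lemma 5.** We have $\omega_1\wedge\omega_2=0$ for all $\omega_1,\omega_2\in W$.

*Proof.* We first show that the $2$-form $\omega_1\wedge\omega_2$ has a zero along each $C_p$.

Take a small ball $U$ around $p\in\Sigma_5$, with affine coordinates $x,y$ centered at $p$. After multiplying $w$ by a unit, the cover is $w^5=Q_p(x,y)$. In the chart $y=sx$, $w=x^{m_p/5}v$, the surface $S$ is an open subset of $\mathbb C\times C_p$, with $C_p=\{x=0\}$. The Euler field $x\partial_x+y\partial_y$ lifts to a $G$-invariant holomorphic vector field $\xi$ on $\varpi^{-1}(U)$. In this chart $\xi=x\partial_x$.

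Let $\omega\in V_j$ with $j\in\{2,3\}$. The holomorphic function $\omega(\xi)$ transforms under $G$ like $w^{5-j}$. It therefore equals $w^{5-j}\varphi$, with $\varphi$ holomorphic on $U\setminus\{p\}$. By Hartogs' theorem, $\varphi$ is holomorphic on $U$. Since $5-j\ge2$, the function $\omega(\xi)$ is divisible by $x^2$. So $\omega(\partial_x)$ vanishes along $C_p$. By linearity this holds for every $\omega\in W$, and hence $\omega_1\wedge\omega_2$ vanishes along $C_p$.

Suppose that $\omega_1\wedge\omega_2\neq0$. Then $K_S-\sum_{p\in\Sigma_5}C_p$ is the class of an effective divisor. Take a nonzero $\omega$ in $V_2$ or $V_3$, and let $\theta=[i\,\omega\wedge\bar\omega]$. This class is nonnegative on effective divisors.

The ramification divisor of $\varpi$ is supported on the boundary and contains each $C_p$ with coefficient one. The class $\theta$ vanishes on all other boundary components. Therefore
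$$\theta\cdot\Big(K_S-\sum_pC_p\Big)=\theta\cdot\varpi^*K_{\mathbb P^2}=-15\,h(\omega)<0,$$
a contradiction. ∎

**Proof that $e_5\le1$.** Suppose that $e_5\ge2$. By Lemma 5 and the Castelnuovo–de Franchis theorem, there is a morphism $\pi:S\to B$ onto a smooth curve of genus $g$ with $W\subset\pi^*H^0(B,\Omega_B^1)$.

The space $\pi^*H^1(B,\mathbb C)$ contains $W\oplus\overline W$, which is the sum of the $\zeta^2$- and $\zeta^3$-eigenspaces of $H^1(S,\mathbb C)$. Being defined over $\mathbb Q$, it contains all four nontrivial eigenspaces. So $g\ge2e_5\ge4$.

Let $T$ be the set of $p\in\Sigma_5$ for which $\pi|_{C_p}$ is nonconstant, and let $n_p$ be its degree. Fix a nonzero $\omega$ in $V_2$ or $V_3$. It pulls back to zero on a curve exactly when $\pi$ contracts that curve. So (5) gives
$$d^2\le\sum_{p\in T}m_p^2. \tag{12}$$
For $p\in T$, the Riemann–Hurwitz formula gives
$$4m_p-10=2g(C_p)-2\ge n_p(2g-2). \tag{13}$$

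It suffices to find a coloring for which every point outside $T$ is monochromatic and $\Lambda_p\ge0$ for all $p\in T$. Indeed, (6) and (9), with $r=3$, then give $\sum_Tm_p^2<d^2$, contradicting (12).

*Case 1: $m_p\ge10$ for all $p\in T$.* Use a single color. By (9), $\Lambda_p\ge m_p(m_p-6)>0$ on $T$.

*Case 2: $m_p=5$ for some $p\in T$.* At this point, (13) and $g\ge4$ force $n_p=1$. Thus $B\cong C_p$ and $g=6$. Now (13) gives $n_p\le(2m_p-5)/5$ for every $p\in T$.

Color each line $L$ by the point $\pi(R_L)\in B$. Let $q\notin T$ be a point of the arrangement. The fiber $\varpi^{-1}(q)$ is connected, because the normal surface $w^5=Q$ has only one point over $q$. This fiber is contracted by $\pi$ and meets $R_L$ for every $L\ni q$. So $q$ is monochromatic.

For $p\in T$, the curves $R_L$ with $L\ni p$ meet $C_p$ in distinct points. Hence $x_i(p)\le n_p$ for every color $i$, and (8) gives
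$$\Lambda_p\ge2m_p^2-6m_p-4m_pn_p\ge\tfrac25m_p(m_p-5)\ge0 .\qquad∎$$

Together with §4 and (F2), this gives
$$b_1(F)-(d-1)=(e_2+2e_4)+2e_3+4e_5\le\max(16,8,4).$$
Theorem A is proved.

## 6. Rank at least five

By (F1) we may assume $r=5$. By the rank four case, only $e_3$ can be nonzero. Suppose that $e_3\ne0$, and color $\mathcal A$ by the map $c:\mathcal A\to\mathbb F_3$ of (F3). Let $d_0,d_1,d_2$ be the sizes of the color classes.

Let $T\subset\Sigma_3$ be the set of points that are not monochromatic. At such a point, (F3) gives
$$x_0\equiv x_1\equiv x_2\pmod 3 .$$
So $T$ consists of some number $n$ of triple points with $x_0=x_1=x_2=1$, and of a set $T'$ of points with $m_p\ge6$. Put
$$\delta=d^2-\sum_{p\in T}m_p^2,\qquad \mu_p=\max_ix_i(p).$$

By (5), $\sum_{\Sigma_3\setminus T}m_p^2\ge\delta$. By (9), each point of $\Sigma_3\setminus T$ contributes at least $5m_p(m_p-2)\ge\frac53m_p^2$ to the left side of (6). Points outside $\Sigma_3$ contribute nonnegatively. Hence
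$$\sum_{p\in T}\Lambda_p<2\delta-\tfrac53\delta=\tfrac13\delta. \tag{14}$$
The next two lemmas together contradict (14), and so complete the proof of Theorem C.

**Lemma 6.** We have $\delta\le2\sum_{p\in T'}\mu_pm_p$.

*Proof.* Counting pairs of different colors gives $d_id_j=\sum_Tx_ix_j$ for $i\ne j$. Hence $\delta=\delta_0+\delta_1+\delta_2$, where $\delta_i=d_i^2-\sum_Tx_i^2$. By the same count and Cauchy–Schwarz, at most one $\delta_i$ is positive. Rename the colors so that $\delta_1,\delta_2\le0$ and $d_1\ge d_2$. Since $c$ is not constant, $d_1>0$.

Put $M_{ij}=\sum_{T'}x_ix_j$. Then
$$d_0d_1=n+M_{01},\qquad n\le d_1d_2\le d_1^2 .$$
At each point of $T'$ we have $x_1^2\le2x_1(x_1-1)+x_1x_2$, because $x_1=1$ forces $x_2\ge1$. Summing gives
$$M_{11}\le2d_1(d_1-1)+d_1d_2\le3d_1^2 .$$
Since $M_{01}^2\le M_{00}M_{11}$, we obtain
$$d_0^2=\frac{n^2+2nM_{01}+M_{01}^2}{d_1^2}\le n+2M_{01}+3M_{00}.$$
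Therefore
$$\delta\le\delta_0=d_0^2-n-M_{00}\le2\sum_{T'}x_0(x_0+x_1)\le2\sum_{T'}\mu_pm_p .\qquad∎$$

**Lemma 7.** We have $\Lambda_p\ge0$ on $T\setminus T'$, and $\Lambda_p\ge\frac23\mu_pm_p$ on $T'$.

*Proof.* We drop the subscript $p$. For $r=5$, estimate (8) reads
$$\Lambda\ge6m^2-10m-8\sum_i x_i^2 .$$
At a triple point of $T$ the right side is $0$.

Now let $m\ge6$. If $\mu\le m/2$, then $\sum x_i^2\le\mu m$ gives
$$\Lambda-\tfrac23\mu m\ge6m^2-10m-\tfrac{26}3\mu m\ge\tfrac53m(m-6)\ge0 .$$

Suppose that $\mu>m/2$, and put $s=m-\mu$. Let $z\le\mu$ be the length of the vector $N_i$ of the most frequent color. The other vectors have total length at most $s$, so $|\sum N_i|\ge\max(z-s,0)$. The definition of $\Lambda$ gives
$$\Lambda\ge6m^2-10m-3\mu^2-8s^2+\phi(z),\qquad \phi(z)=10\max(z-s,0)^2-5z^2 .$$
The function $\phi$ decreases on $[0,2s]$ and increases afterwards.

If $\mu\le2s$, then $\phi(z)\ge\phi(\mu)$. With $y=\mu-s\ge1$, this gives $\Lambda\ge2m^2-10m+6y^2$. Since $2\mu=m+y$,
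$$\Lambda-\tfrac23\mu m\ge\tfrac13(m-6)(5m-y)+2y(3y-1)\ge0 .$$

If $\mu\ge2s$, then $\phi(z)\ge\phi(2s)=-10s^2$. In this range $3\mu^2+18s^2\le3m^2+3s^2\le\frac{10}3m^2$. Hence
$$\Lambda-\tfrac23\mu m\ge2m^2-10m>0 .\qquad∎$$

## 7. Real line arrangements

Let $\mathcal A$ be an essential line arrangement defined over $\mathbb R$. A *chamber* is a component of the complement of its lines in $\mathbb{RP}^2$. Relations attached to chambers also underlie the topological algorithms of [Y, XY]. Here we combine such relations with the holomorphic description (3) and with an Euler count in the style of Melchior's inequality.

**Lemma 8.** Let $T$ be a nonempty set of points of $\mathcal A$. For some $p\in T$, fewer than eight of the $2m_p$ chambers at $p$ have a second vertex in $T$.

*Proof.* Suppose not, and lift everything to the sphere $S^2$. The lines become great circles, $T$ becomes antipodally symmetric, and each closed chamber is a convex polygon in an open hemisphere.

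In each chamber $C$ with at least two vertices in $T$, choose an interior point and join it to those vertices. This gives a simple bipartite plane graph $\Gamma$, which meets the great circles exactly in $T$. Its degrees satisfy $\deg p\ge8$ and $\deg C\ge2$.

If a face of $\Gamma$ is a disc, define its length to be that of its boundary walk. This length is even and at least $4$. Give all other faces length $\infty$; they have nonpositive Euler characteristic. Let $l,l'$ be the lengths of the faces on the two sides of an edge $pC$. Euler's formula gives
$$\sum_{\text{edges }pC}\left(\frac1{\deg p}+\frac1{\deg C}+\frac1l+\frac1{l'}-1\right)\ge2 .$$
So some edge $pC$ satisfies $1/\deg C+1/l+1/l'>7/8$. This forces $\deg C=2$ and $l,l'\le6$.

Consider either side of the polygon $C$ at $p$. It starts into one of these two faces. Follow its great circle from $p$ until it first meets $\Gamma$ again, at a point $p'\in T$. This happens at the latest at $-p$.

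The points $p$ and $p'$ lie on a boundary walk of length at most $6$, so they are vertices of a common chamber $C'$. In particular $p'\neq-p$, and by convexity the arc we followed is a side of $C'$. It therefore has no vertex of the arrangement in its interior. So it is also the side of $C$ along which we started.

Thus both neighbors of $p$ on the polygon $C$ belong to $T$. This gives $\deg C\ge3$, a contradiction. ∎

We return to the notation of §2. For $p\in\Sigma_k$, the lines through $p$ cut the circle $E_p(\mathbb R)$ into $m_p$ arcs. Each arc corresponds to two opposite chambers at $p$. The *period* of $\omega\in V_j$ on an arc is its integral over a lift of that arc to $C_p$. Whether it vanishes does not depend on the lift.

**Lemma 9.** Let $0\neq\omega\in V_j$.

1. If $\omega|_{C_p}\ne0$, then at most $jm_p/k-2$ of the $m_p$ periods at $p$ vanish.
2. There is a point $p\in\Sigma_k$ with $\omega|_{C_p}\ne0$ at which at most three periods are nonzero.

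*Proof.* (1) By (3), each period is a nonzero constant times the integral, over the corresponding arc, of
$$f(\cos t,\sin t)\,|Q_p(\cos t,\sin t)|^{-j/k}\,dt .$$
If this integral vanishes, then the real and imaginary parts of $f$ each have a zero in the open arc. At least one of these two real binary forms is nonzero. It has at most $jm_p/k-2$ zeros in $\mathbb{RP}^1$.

(2) The set $T=\{p\in\Sigma_k:\omega|_{C_p}\neq0\}$ is nonempty by Lemma 1.

The closure of a chamber in $X(\mathbb R)$ is a closed disc, bounded by segments of the curves $\tilde L$ and arcs of the curves $E_p$. Its interior lifts to $Y$. Since $Y\to X$ is finite, the lift extends continuously to the closed disc.

The form $\omega$ is closed, and the fibers of $S\to Y$ are points or chains of rational curves. So $\omega$ has continuous local primitives on $Y$, and its integral around the lifted boundary is zero. Only arcs at points of $T$ contribute to this integral. Hence a chamber with a nonzero period at one vertex has a second vertex in $T$.

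If every $p\in T$ had at least four nonzero periods, there would be at least eight such chambers at each $p\in T$. This contradicts Lemma 8. ∎

**Proof of Theorem B.** Let $k=2$, and suppose that $0\ne\omega\in V_1$. By Lemma 9(1), at least $m_p/2+2\ge4$ periods are nonzero at every point with $\omega|_{C_p}\neq0$. This contradicts Lemma 9(2). So $e_2=0$.

Now let $k\in\{3,4\}$ and $j=k-1$. By §4, $e_k=\dim V_j$. Suppose that this is at least $2$.

Take $Q$ real. Conjugating $x,y,w$ defines an antiholomorphic involution $\tau$ of $S$, which preserves each $C_p$ and satisfies $\tau\sigma=\sigma^{-1}\tau$. The antilinear involution $\omega\mapsto\overline{\tau^*\omega}$ therefore preserves $V_j$ and each $h_p$. For this real structure on $V_j$, the forms $h_p$ and $h$ are given by real symmetric matrices.

Let $W\subset V_j$ be a two-dimensional subspace defined over $\mathbb R$, and let $\omega_1,\omega_2$ be any real $h$-orthonormal basis of $W$. The form $\omega=(\omega_1+i\omega_2)/\sqrt2$ satisfies $h(\omega)=1$ and
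$$h_p(\omega)=\tfrac12\big(h_p(\omega_1)+h_p(\omega_2)\big).$$
By (4), the vectors $(h_p(\omega_1))_p$ and $(h_p(\omega_2))_p$ and their midpoint all have Euclidean length one. So $h_p(\omega_1)=h_p(\omega_2)$ for all $p$. Since the real orthonormal basis was arbitrary, each $h_p|_W$ is a multiple of $h|_W$. Thus the restriction of $W$ to $C_p$ is either zero or injective.

Suppose it is injective, and let $a$ be the number of arcs at $p$ whose period vanishes on all of $W$. By Lemma 9(1), $a<m_p$. Since $\dim W=2$, some nonzero element of $W$ has one further vanishing period. Lemma 9(1) then gives $a+1\le jm_p/k-2$, so $a\le m_p-4$.

A general $\omega\in W$ therefore has at least four nonzero periods at every point with $\omega|_{C_p}\ne0$. This contradicts Lemma 9(2).

Hence $e_3\le1$ and $e_4\le1$. By Theorem A they are not both nonzero, and by (F2) $e_k=0$ for $k\ge5$. So $b_1(F)$ is $d-1$ or $d+1$. ∎
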